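\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\detp}{\det\nolimits_+}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Partial regularity between unequal dimensions]{Partial regularity for optimal transport between unequal dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study optimal maps $T$ from a domain of $\R^m$ to a domain of $\R^n$ with $n<m$. For H\"older densities and a class of costs containing the squared distance to a submanifold, we show that on open sets of full mass $T$ is a $C^{1,\alpha}$ submersion and both Kantorovich potentials are $C^{2,\alpha}$. We also show that partial regularity fails for continuous densities, and for general smooth, twisted and non-degenerate costs.
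\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the transport problem
\begin{equation}\label{eq:problem}
\min_{\pi\in\Pi(\rho_0,\rho_1)}\int c(x,y)\dd\pi,
\end{equation}
where $\rho_0$ and $\rho_1$ are probability densities on bounded open sets $X\subset\R^m$ and $Y\subset\R^n$ of different dimensions, $k=m-n\ge1$. For twisted costs the minimiser is induced by a map $T$, and $T(x)$ minimises $c(x,\cdot)+\phi$, where $(\psi,\phi)$ are Kantorovich potentials. The points sent to $y$ form a piece of the $k$-dimensional \emph{fibre} $\Sigma(y,\nabla\phi(y))$, where
\[
\Sigma(y,p)=\{x\colon \nabla_yc(x,y)+p=0\}.
\]
McCann and Pass \cite{MP} showed that for a.e.\ $y$,
\begin{equation}\label{eq:MP}
\rho_1(y)=\int_{\partial^c\phi(y)}\frac{\det\big(\nabla^2\phi(y)+\nabla^2_{yy}c(x,y)\big)}{\sqrt{\det\big((\nabla^2_{xy}c)^T\nabla^2_{xy}c\big)}}\,\rho_0(x)\dd\mathcal H^k(x),
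\end{equation}
where $\partial^c\phi(y)$ is the set of $x$ for which $y$ minimises $c(x,\cdot)+\phi$. The equation is nonlocal, since this set depends on all the values of $\phi$. They left open the question of when $\phi$ is $C^{2,\alpha}$ and the matrix in \eqref{eq:MP} is positive definite. Our goal is to prove that both properties hold outside closed sets of zero mass.

We work with the following class of costs.

\begin{assumption}\label{ass}
The cost $c$ is $C^3$ in a neighbourhood of $\overline X\times\overline Y$. For $x\in\overline X$, $y\in Y$ and $y'\in\overline Y\setminus\{y\}$,
\begin{equation}\label{ass1}
\nabla_xc(x,y')\neq\nabla_xc(x,y)\qquad\text{and}\qquad\nabla^2_{xy}c(x,y)\colon\R^n\to\R^m\ \text{ is injective}.
\end{equation}
Moreover, whenever $x'\in\overline X$ satisfies $\nabla_yc(x',y)=\nabla_yc(x,y)$,
\begin{equation}\label{ass2}
c(x',y')-c(x',y)-c(x,y')+c(x,y)\le\Lambda\,\big|\Pi_{x,y}\big(\nabla_xc(x,y')-\nabla_xc(x,y)\big)\big|.
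\end{equation}
Here $\Lambda$ is locally uniform in $y\in Y$, and $\Pi_{x,y}$ is the orthogonal projection onto the tangent space of the fibre, that is, onto the orthogonal complement of the range of $\nabla^2_{xy}c(x,y)$.
\end{assumption}

Condition \eqref{ass1} consists of the usual twist and non-degeneracy hypotheses. Condition \eqref{ass2} replaces the twist in the other variable, which makes it trivially true when $m=n$ but cannot hold when $m>n$. It is satisfied by $|x-\Phi(y)|^2$ for every embedding $\Phi$, and more generally by weak Ma--Trudinger--Wang costs restricted to an arbitrary submanifold, see Section \ref{sec:prelim}.

If $\rho_0$ does not vanish on $\partial X$, the boundary enters \eqref{eq:MP}. In that case we require that whenever $\Sigma(y_0,p_0)$ meets $X$, there is $C>0$ with
\begin{equation}\label{eq:bdry}
\mathcal H^k\big(\Sigma(y,p)\cap\{\operatorname{dist}(\cdot,\partial X)\le t\}\big)\le Ct\qquad\text{for $(y,p)$ near $(y_0,p_0)$ and small $t>0$.}
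\end{equation}

\begin{theorem}\label{thm:main}
Let $\alpha\in(0,1)$, let $c$ satisfy Assumption \ref{ass}, and let $\rho_0\in C^\alpha(\overline X)$, $\rho_1\in C^\alpha_{\rm loc}(Y)$. Suppose that $\rho_0=0$ on $\partial X$ or that \eqref{eq:bdry} holds. Then there are open sets $X'\subset X$ and $Y'\subset Y$ with $\rho_0(X')=\rho_1(Y')=1$ such that $\psi\in C^{2,\alpha}_{\rm loc}(X')$, $\phi\in C^{2,\alpha}_{\rm loc}(Y')$, and $T$ is a $C^{1,\alpha}_{\rm loc}$ submersion of $X'$ onto $Y'$. Moreover,
\[
\nabla^2\phi(T(x))+\nabla^2_{yy}c(x,T(x))>0\qquad\text{for all }x\in X'.
\]
\end{theorem}

The model case is that of Brenier maps onto submanifolds. Since $\rho_0$ may vanish, the next statement covers all compactly supported $\rho_0\in C^\alpha(\R^m)$.

\begin{corollary}\label{cor}
Let $X\subset\R^m$ be bounded, open and convex, and let $S\subset\R^m$ be a compact $C^3$ submanifold without boundary, of dimension $1\le n<m$. Let $\rho_0\in C^\alpha(\overline X)$ and $\rho_1\in C^\alpha(S)$ be probability densities. Then the Brenier map from $\rho_0\dd x$ to $\rho_1\dd\mathcal H^n|_S$ is a $C^{1,\alpha}_{\rm loc}$ submersion into $S$ on an open set of full $\rho_0$-measure.
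\end{corollary}

For $m=n$, partial regularity is due to Figalli and Kim \cite{FK} for the quadratic cost and to De Philippis and Figalli \cite{DPF} for general smooth costs. Variational proofs were given in \cite{GO,OPR}, and Goldman and Koch \cite{GK} treated $p$-costs away from fixed points. For $m>n$, Pass \cite{Pass} showed that $c$-convexity of the target, on which the global regularity theory rests, forces the problem to reduce to one between equal dimensions. Singularities are therefore to be expected, the simplest being that of the map $x/|x|$ from the ball onto the sphere. One-dimensional targets were studied, under conditions linking the cost to the densities, in \cite{Pass,CMP,MP}. For $1<n<m$, higher regularity is derived in \cite{MP} when $\phi$ is already known to be $C^{2,\alpha}$ and to solve a local version of \eqref{eq:MP}. We are not aware of an earlier unconditional result of this kind for $1<n<m$, apart from the reducible case.

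One step of our proof has a parallel in \cite{GK}. There, as in \cite{BJR}, the two-point optimality inequality is tested along a ray. The resulting $L^\infty$ bound keeps the transport near a typical point away from the set where the problem degenerates, and an $\e$-regularity theorem then applies. A similar test gives us a quadratic separation at one typical point of a fibre (Lemma \ref{lem:ray}). However, we cannot discard the rest of the fibre, because the image of a piece of $\rho_0$ is a priori as rough as $\nabla^2\phi$. We must follow the fibre up to the edge of $\partial^c\phi(y)$, where the determinant in \eqref{eq:MP} may vanish.

We use \eqref{ass2} to turn the separation at one point into control of this edge. Suppose that $\phi$ is $\e r^2$-close to a quadratic polynomial at scale $r$. When $y$ moves by $r$, a competitor $y'$ at distance $R\ge r$ changes $\partial^c\phi(y)$ by a set of measure $O(r/R)$. It does so only where the determinant is $O(\e(R/r)^\alpha)$. Summing over $R$, we find that the nonlocal effects have size $\e^{2/(1+\alpha)}\ll\e$. Hence \eqref{eq:MP} linearises to a \emph{local} equation with constant coefficients. We conclude by an improvement of flatness in the spirit of Caffarelli \cite{Caf} and Savin \cite{Savin}.

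For $m=n$, continuous positive densities suffice for $T$ to be continuous outside a closed null set \cite{DPF}. Our second result shows that this is false for $m>n$. It also shows that \eqref{ass2} cannot be dropped.

\begin{theorem}\label{thm:sharp}
\textup{(i)} Let $m=3$, $n=2$ and $c(x,y)=\frac12|x-\Phi(y)|^2$ with $\Phi(y)=(y,-\frac12|y|^2)$. There are convex sets $X$, $Y$, a constant density $\rho_0$ and a positive density $\rho_1\in C(\overline Y)$ such that $T$ is not continuous on any open subset of $X$ of full measure.

\textup{(ii)} Let $m=2$, $n=1$. There are a $C^\infty$ cost satisfying \eqref{ass1} and densities $\rho_0\in C_c^\infty(X)$, $\rho_1\in C_c^\infty(Y)$ such that $T$ is not $C^1$ on any open set of full $\rho_0$-measure.
\end{theorem}

We do not claim that \eqref{ass2} is necessary for a given cost. Nor do we obtain regularity beyond $C^{2,\alpha}$ for smoother data. The edge of $\partial^c\phi(y)$ may be determined by points of the singular set, so the usual bootstrap is not available.

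Section \ref{sec:prelim} contains examples of admissible costs, the derivation of Corollary \ref{cor}, and two auxiliary lemmas. The estimates on the fibres are in Section \ref{sec:linfty}. Theorems \ref{thm:main} and \ref{thm:sharp} are proved in Sections \ref{sec:main} and \ref{sec:examples}.

\section*{Notation}
We write $f\les g$ or $f=O(g)$ for bounds up to a constant. In Sections \ref{sec:linfty} and \ref{sec:main} this constant may depend on the data and on the base point $x_0$ fixed there. A further dependence on a parameter $M$ is indicated by $\les_M$ or $O_M$. Densities are extended by zero and identified with the corresponding measures. Matrices carry the operator norm. For a symmetric matrix $N$ we set $\detp N=\det N$ if $N\ge0$, and $\detp N=0$ otherwise. This function is locally Lipschitz.

\section{Preliminaries}\label{sec:prelim}
By Kantorovich duality, see \cite[Chapters 5 and 10]{Villani}, there are continuous functions
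\[
\psi(x)=\max_{y\in\overline Y}\big(-\phi(y)-c(x,y)\big),\qquad \phi(y)=\max_{x\in\overline X}\big(-\psi(x)-c(x,y)\big)
\]
such that optimal plans are concentrated on the set where equality holds in
\begin{equation}\label{eq:dual}
\psi(x)+\phi(y)+c(x,y)\ge0.
\end{equation}
Both functions are locally semi-convex. By \eqref{ass1}, for $\rho_0$-a.e.\ $x$ the function $c(x,\cdot)+\phi$ has a unique minimiser $T(x)$, which lies in $Y$. Conversely, a map which selects a minimiser of $c(x,\cdot)+\phi$ for some continuous $\phi$ is optimal between $\rho_0$ and its image.

We call $x_0\in X$ \emph{good} if $\rho_0(x_0)>0$, the function $c(x_0,\cdot)+\phi$ has a minimiser $y_0\in Y$, and $\psi$ and $\phi$ have second-order Taylor expansions at $x_0$ and $y_0$. Since $T_\#\rho_0$ is absolutely continuous, Alexandrov's theorem shows that $\rho_0$-a.e.\ point is good.

\subsection*{Admissible costs}
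Let $\Phi$ be a $C^3$ immersion of a neighbourhood of $\overline Y$ into $\R^m$, with $\Phi(y')\ne\Phi(y)$ for $y\in Y$ and $y'\in\overline Y\setminus\{y\}$.

(a) Let $c(x,y)=\frac12|x-\Phi(y)|^2$. Then \eqref{ass1} holds and the fibres are affine. The left-hand side of \eqref{ass2} equals $(x-x')\cdot(\Phi(y')-\Phi(y))$, and $x-x'$ is tangent to the fibre. So \eqref{ass2} holds with $\Lambda=\operatorname{diam}X$.

If $X$ is convex, \eqref{eq:bdry} holds too. Indeed, there is $d>0$ such that each fibre close to $\Sigma(y_0,p_0)$ contains a point $x_1$ with $B_{2d}(x_1)\subset X$. The $t$-neighbourhood of $\partial X$ then lies between the dilates of $X$ about $x_1$ with ratios $1\pm t/d$, and these dilations preserve the fibre.

Corollary \ref{cor} thus follows from Theorem \ref{thm:main}. Cover $S$ by finitely many coordinate balls $D_i$, each relatively compact in a chart. The open sets $D_i\setminus\bigcup_{l<i}\overline{D_l}$ are disjoint and cover $S$ up to a null set. Placing their coordinate domains far apart in $\R^n$ gives $Y$ and $\Phi$ as above, and the Brenier map is $\Phi\circ T$.

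(b) Let $c(x,y)=\hat c(x,\Phi(y))$. Assume that $\hat c$ is $C^4$, twisted in both variables, non-degenerate, and satisfies the weak Ma--Trudinger--Wang condition on a pair of compact, mutually $\hat c$-convex domains containing $\overline X$ and $\Phi(\overline Y)$. Let $x_t$ be the $\hat c$-segment with respect to $\Phi(y)$ from $x'$ to $x$. It stays in the fibre. It is known that $f(t)=c(x_t,y)-c(x_t,y')$ satisfies $f''\ge-C|f'|$, see \cite{KM,GuKi}. If $f(1)>f(0)$, the mean value theorem and Gronwall's lemma give $f(1)-f(0)\le e^Cf'(1)$. This implies \eqref{ass2}.

(c) Suppose that \eqref{ass1} holds and $|\nabla_xc|\equiv1$, as for the distance $|x-\Phi(y)|$ when $\overline X\cap\Phi(\overline Y)=\emptyset$. Write $e=\nabla_xc(x,y)$ and $e'=\nabla_xc(x,y')$. Then $e$ is tangent to the fibre, so $|\Pi_{x,y}(e'-e)|\ge\frac12|e'-e|^2\ges|y'-y|^2$. The left-hand side of \eqref{ass2} is $O(|y'-y|^2)$, so \eqref{ass2} holds.

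\subsection*{Two lemmas}
The first lemma bounds the transition layer of an infimum of arbitrarily many functions.

\begin{lemma}\label{lem:shell}
Let $V\subset\R^k$ be a ball, $W\subset V$ measurable, and $\lambda,\kappa>0$. Let $\G\subset C^1(V)$ be a family whose gradients have a common modulus of continuity. Assume that $|\nabla g(z)|\ge\kappa$ whenever $g\in\G$, $z\in W$ and $g(z)\le\lambda$. Then
\[
\big|\{z\in W\colon |\inf\nolimits_{g\in\G}g(z)|\le t\}\big|\le Ct\qquad\text{for all }t>0,
\]
where $C$ depends only on $V$, $\lambda$, $\kappa$ and the modulus.
\end{lemma}
\begin{proof}
We may assume $2t\le\lambda$. Write $V$ as a finite union of convex sets $Q$ on which all the gradients oscillate by at most $\kappa/4$. Fix finitely many unit vectors $e$ such that every $a\in\R^k$ satisfies $a\cdot e\ge|a|/2$ for one of them. Let $g_{Q,e}$ be the infimum of those $g\in\G$ with $\partial_eg\ge\kappa/4$ in $Q$.

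If $z\in W\cap Q$ and $|\inf_\G g(z)|\le t$, some $g\in\G$ has $g(z)\le2t$, and thus $|\nabla g(z)|\ge\kappa$. Hence $-t\le g_{Q,e}(z)\le2t$ for some $e$. In $Q$, the function $g_{Q,e}$ grows at rate at least $\kappa/4$ in the direction $e$. The claim follows from Fubini's theorem.
\end{proof}

The second lemma is a version of the approximation step in \cite{Savin}. Since \eqref{eq:MP} is nonlocal, we can only use test functions which touch on the whole ball, and so we include a proof. It relies on inf- and sup-convolutions, a standard device for viscosity solutions going back to \cite{Jensen}.

\begin{lemma}\label{lem:flat}
Given $n$, $\alpha\in(0,1)$ and $\Lambda_0\ge1$, there are $\theta,\eta\in(0,\frac14)$ and $C_0,M_0\ge2$ with the following property. Let $L=\tr(\A\nabla^2)$ with a constant symmetric matrix $\Lambda_0^{-1}\le\A\le\Lambda_0$. Let $\gamma\in\R$ and let $v\in C(\overline B_1)$ satisfy $|v|\le1$. Suppose that for all $\xi\in B_{3/4}$ and all $h\in C^2(\overline B_1)$ with $|\nabla h|+|\nabla^2h|\le M_0$,
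\begin{equation}\label{eq:visc}
\begin{aligned}
Lh(\xi)&\le\gamma+\eta\quad\text{if $\xi$ is the only minimum point of $v-h$ in $\overline B_1$},\\
Lh(\xi)&\ge\gamma-\eta\quad\text{if $\xi$ is the only maximum point of $v-h$ in $\overline B_1$}.
\end{aligned}
\end{equation}
Then there is a polynomial $q$ of degree at most two with $|q(\xi)|\le C_0(1+|\xi|^2)$ in $\R^n$ and $|v-q|\le\theta^{2+\alpha}$ in $B_\theta$.
\end{lemma}
\begin{proof}
Constants in this proof depend only on $n$ and $\Lambda_0$. Let $\kappa\gg1$ be chosen below, and let $M_0$ be a large multiple of $\kappa^2$.

The function $v+8|\cdot|^2$ attains its minimum at some $\hat\xi\in\overline B_{1/2}$. Testing with $h=-8|\cdot|^2-|\cdot-\hat\xi|^2$ bounds $\gamma$ from below. Together with the symmetric argument this gives $|\gamma|\les1$.

\textbf{Step 1: Regularisation.} For $t\in\{\kappa,\kappa^2\}$ set
\[
v_t(\xi)=\min_{\xi'\in\overline B_1}\Big(v(\xi')+\frac t2|\xi-\xi'|^2\Big),\qquad v^t=-(-v)_t.
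\]
Then $-1\le v_t\le v\le v^t\le1$ in $B_1$. We claim that, as distributions,
\begin{equation}\label{eq:super}
Lv_t\le\gamma+\eta\qquad\text{and}\qquad Lv^t\ge\gamma-\eta\qquad\text{in }B_{2/3}.
\end{equation}
By symmetry we consider only $v_t$. As $v_t$ is semi-concave, it suffices to argue at a point $\xi\in B_{2/3}$ where it is twice differentiable. Let $a=\nabla v_t(\xi)$ and $B=\nabla^2v_t(\xi)\le t\,\Id$. The minimiser is $\xi'=\xi-a/t$, and $|a|\le2\sqrt t$, so that $\xi'\in B_{3/4}$. Minimality of $\xi'$ gives
\begin{equation}\label{eq:parab}
v(\xi'+e)\ge v(\xi')+a\cdot e-\frac t2|e|^2\qquad\text{whenever }\xi'+e\in\overline B_1.
\end{equation}
Using $\xi'+e$ as a competitor for $v_t(\xi+e)$ gives
\[
v(\xi'+e)\ge v(\xi')+a\cdot e+\tfrac12Be\cdot e+o(|e|^2).
\]
Suppose that $\tr(\A B)>\gamma+\eta$. Since $B\le t\,\Id$, this forces $|B|\les t$. Let $\omega\in C_c^\infty(B_1;[0,1])$ equal $1$ near $0$, and put
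\[
h(\xi'+e)=a\cdot e+\tfrac12\omega(e/s)Be\cdot e-\tfrac t2(1-\omega(e/s))|e|^2-\tau|e|^2.
\]
For $\tau\in(0,1)$ and $s$ small depending on $\tau$, the only minimum point of $v-h$ is $\xi'$. Moreover $|\nabla h|+|\nabla^2h|\les t$ uniformly in $s$. Thus $\tr(\A(B-2\tau\Id))\le\gamma+\eta$, which is a contradiction for small $\tau$.

\textbf{Step 2: The contact set.} By \eqref{eq:super}, $\gamma+\eta-Lv_\kappa$ is a non-negative measure. Testing it with a cut-off function and using $|v_\kappa|\le1$, we find $|Lv_\kappa|(B_{3/5})\les1$. In $B_{3/5}$, the function $v_\kappa$ is therefore the potential of a measure of bounded mass plus an $L$-harmonic function bounded in $L^1$. The weak-$L^1$ Calder\'on--Zygmund estimate \cite[Chapter II]{Stein}, applied to mollifications, yields for the pointwise Hessian
\[
\big|\{\xi\in B_{1/2}\colon|\nabla^2v_\kappa(\xi)|>\kappa^{1/2}\}\big|\les\kappa^{-1/2}.
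\]
The map $\xi\mapsto\xi'=\xi-\nabla v_\kappa(\xi)/\kappa$ is the gradient of a convex function and moves points by at most $2\kappa^{-1/2}$. Outside the above set, its Jacobian is at least $(1-\kappa^{-1/2})^n$ a.e.\ in $B_{1/2}$. Its image therefore covers $B_{1/2}$ up to a set of measure $O(\kappa^{-1/2})$. At a point $\xi'$ of the image, \eqref{eq:parab} with $t=\kappa$ gives
\[
v_{\kappa^2}(\xi')\ge v(\xi')+\min_{s\ge0}\Big(-2\sqrt\kappa\,s+\frac{\kappa^2-\kappa}2s^2\Big)=v(\xi')-\frac2{\kappa-1}.
\]
The same argument applies to $-v$. Hence $d=v^{\kappa^2}-v_{\kappa^2}\in[0,2]$ satisfies $\int_{B_{1/2}}d\les\kappa^{-1/2}$.

\textbf{Step 3: Conclusion.} Since $Ld\ge-2\eta$, the mean value inequality gives $d\les\kappa^{-1/2}+\eta$ in $\overline B_{1/3}$. Let $H$ solve $LH=\gamma$ in $B_{1/3}$ with $H=v$ on $\partial B_{1/3}$. Comparing $H$ with $v_{\kappa^2}$ and $v^{\kappa^2}$ by means of \eqref{eq:super}, we get $|v-H|\les\kappa^{-1/2}+\eta$ in $B_{1/3}$. Also $\|H\|_{C^3(B_{1/4})}\les1$. If $q$ is the second-order Taylor polynomial of $H$ at $0$, then
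\[
|v-q|\les\theta^3+\kappa^{-1/2}+\eta\qquad\text{in }B_\theta.
\]
We choose first $\theta$, and then $\kappa$ and $\eta$.
\end{proof}

\section{\texorpdfstring{$L^\infty$}{L-infinity}-bounds and stability of the fibres}\label{sec:linfty}
In this section and the next, the hypotheses of Theorem \ref{thm:main} are in force and $x_0$ is a fixed good point. We translate so that $y_0=0$ and fix $\delta_0>0$ with $\overline B_{\delta_0}\subset Y$. Let $P_0$ be the second-order Taylor polynomial of $\phi$ at $0$, and let $p_0=\nabla\phi(0)$. We begin with the test along a ray, following \cite{BJR}; compare \cite{GK}.

\begin{lemma}\label{lem:ray}
There is $\lambda>0$ such that
\begin{equation}\label{eq:growth}
c(x_0,y')+\phi(y')-c(x_0,0)-\phi(0)\ge4\lambda|y'|^2\qquad\text{for all }y'\in\overline Y.
\end{equation}
In particular, $\nabla^2P_0+\nabla^2_{yy}c(x_0,0)\ge8\lambda\,\Id$.
\end{lemma}
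\begin{proof}
Let $e=\nabla_xc(x_0,y')-\nabla_xc(x_0,0)$. By \eqref{ass1} and compactness, $|y'|\les|e|\les1$. We use \eqref{eq:dual} at $(x_0-te,y')$. Since $\nabla\psi(x_0)=-\nabla_xc(x_0,0)$, for small $t>0$ this gives
\[
0\le\psi(x_0)+\phi(y')+c(x_0,y')-t|e|^2+O(t^2|e|^2).
\]
Fix $t$ small, independently of $y'$, and recall that $\psi(x_0)=-\phi(0)-c(x_0,0)$.
\end{proof}

\subsection*{Coordinates on the fibres}
Near each point of the compact set $\Sigma(0,p_0)\cap\overline X$, we can complete $-\nabla_yc(\cdot,y)$ to a coordinate system by adding $k$ linear functions of $x$. This yields finitely many balls $V_i\subset\R^k$ and maps $\chi_i(y,p,z)$, defined for $(y,p)$ near $(0,p_0)$ and $z\in\overline{V_i}$. These maps are $C^2$, each $\chi_i(y,\cdot,\cdot)$ is a diffeomorphism onto its image, and $\chi_i(y,p,z)\in\Sigma(y,p)$. We also obtain smooth functions $\omega_i\ge0$ with $\sum_i\omega_i\le1$ such that, for $(y,p)$ near $(0,p_0)$,
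\[
\sum_i\omega_i=1\ \text{ on }\Sigma(y,p)\cap\overline X,\qquad\Sigma(y,p)\cap\operatorname{supp}\omega_i\subset\chi_i(y,p,V_i).
\]
Let $V$ be the disjoint union of the $V_i$. For $z\in V_i$ write $\chi=\chi_i$ and
\[
w(y,p,z)=(\omega_i\rho_0)(\chi(y,p,z))\,|\det\nabla_{p,z}\chi(y,p,z)|.
\]
The function $w$ is bounded, and
\begin{equation}\label{eq:w}
\|w(y,p,\cdot)-w(\tilde y,\tilde p,\cdot)\|_{L^1(V)}\les t^\alpha,\qquad t=|y-\tilde y|+|p-\tilde p|.
\end{equation}
Indeed, the difference is $O(t^\alpha)$ everywhere if $\rho_0=0$ on $\partial X$. Otherwise it is $O(t^\alpha)$ outside the set where $\operatorname{dist}(\chi,\partial X)\les t$, and this set has measure $O(t)$ by \eqref{eq:bdry}. We fix $z_0\in V$ with $\chi(0,p_0,z_0)=x_0$ and $w(0,p_0,z_0)>0$.

Let $\zeta$ be $C^2$ and $x=\chi_i(y,\nabla\zeta(y),z)$. Differentiating $\nabla_yc(x,y)+\nabla\zeta(y)=0$ shows that the Jacobian of $(y,z)\mapsto x$ is
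\begin{equation}\label{eq:jac}
\big|\det\big(\nabla^2\zeta(y)+\nabla^2_{yy}c(x,y)\big)\big|\,|\det\nabla_{p,z}\chi_i|.
\end{equation}

\subsection*{Flatness}
Given a small $\e_0>0$, choose $\delta\le\min(\e_0,\delta_0/4)$ and then $r_0>0$ such that
\begin{equation}\label{eq:param}
|\phi(y)-P_0(y)|\le\tfrac14\e_0|y|^2\ \text{ in }B_{2\delta},\qquad r_0^\alpha\le\e_0\delta^2.
\end{equation}
Set $\e(R)=\e_0\min\{1,(R/r_0)^\alpha\}$. Consider a centre $\bar y\in B_{r_0}$ and a radius $r\in(0,r_0]$, and write $\e=\e(r)$. From \eqref{eq:param},
\begin{equation}\label{eq:small}
R\le\e(R)\ \text{ for }R\le\delta,\qquad r^\alpha\le\e_0\e,\qquad r/\delta\le\e_0\e.
\end{equation}
Let $M\ge2$ and let $P$ be a polynomial of degree at most two with
\begin{equation}\label{eq:flat}
|\phi-P|\le M\e(R)R^2\quad\text{in }B_R(\bar y),\qquad\text{for all }R\in[r,\delta].
\end{equation}
We always take $\e_0$ small depending on $M$. Comparing \eqref{eq:flat} for $R=r_0$ with \eqref{eq:param} gives
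\begin{equation}\label{eq:close}
|\nabla^2P-\nabla^2P_0|\les_M\e_0,\qquad|\nabla P(\bar y)-p_0|+|P(\bar y)-\phi(0)|\les r_0.
\end{equation}
We call a triple $j=(y,s,p)$ \emph{admissible} if
\[
|y-\bar y|\le\tfrac34r,\qquad|s-P(y)|\le M\e r^2,\qquad|p-\nabla P(y)|\le M\e r.
\]
For such a triple, and with $x=\chi(y,p,z)$, define
\begin{align*}
G_j(z,y')&=c(x,y')+\phi(y')-c(x,y)-s,\\
K_j&=\{z\in V\colon G_j(z,y')\ge0\text{ for all }y'\in\overline Y\setminus B_r(\bar y)\}.
\end{align*}
Thus $K_j$ is the part of the fibre which is not lost to competitors outside $B_r(\bar y)$. For the reference triple $\bar j=(\bar y,P(\bar y),\nabla P(\bar y))$ we write $\bar x(z)$, $\bar w(z)$, $\bar G$ and $\bar K$. Finally, let
\[
N(z)=\nabla^2P+\nabla^2_{yy}c(\bar x(z),\bar y),
\]
and let $\mu(z)$ be the least eigenvalue of $N(z)$. The next proposition is the linearisation of \eqref{eq:MP}.

\begin{proposition}\label{prop}
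Let $\beta=\frac{1-\alpha}{1+\alpha}$. There is $\Lambda_0$, independent of $M$, such that the following holds if $\e_0$ is small depending on $M$. Under \eqref{eq:flat}, there are $\gamma_0\in\R$ and a symmetric matrix $\Lambda_0^{-1}\le\A\le\Lambda_0$ such that
\begin{multline}\label{eq:lin}
\int_K\detp\big(\nabla^2P+\e B+\nabla^2_{yy}c(\chi(y,p,z),y)\big)\,w(y,p,z)\dd z\\
=\gamma_0+\e\tr(\A B)+O_M(\e_0^\beta\e)
\end{multline}
for all admissible $j=(y,s,p)$, all symmetric $B$ with $|B|\le M$, and all measurable $K$ with $K_j\cap\{\mu>2M\e\}\subset K\subset K_j$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Uniform bounds on $G_j$.} Let $j$ be admissible, $x=\chi(y,p,z)$ and $\bar x=\bar x(z)$, so that $|x-\bar x|\les r$. Let $y'\in\overline Y$ with $R=|y'-\bar y|\ge r$. Then $R/4\le|y'-y|\le2R$. If $R\le\delta$, we expand $c(x,\cdot)$ and $P$ at $y$. Using $\nabla_yc(x,y)=-p$, admissibility, \eqref{eq:flat} and $R\le\e(R)$, we get
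\begin{equation}\label{eq:taylor}
G_j(z,y')=\tfrac12N(z)(y'-y)\cdot(y'-y)+O_M(\e(R)R^2).
\end{equation}
For arbitrary $R\ge r$ we write
\begin{multline*}
G_j(z,y')-\bar G(z,y')=\big[c(x,y')-c(x,y)-c(\bar x,y')+c(\bar x,y)\big]\\
-\big[c(\bar x,y)-c(\bar x,\bar y)+s-P(\bar y)\big].
\end{multline*}
The first bracket is $O(rR)$. The second is $O(r^2)$, because $\nabla_yc(\bar x,\bar y)=-\nabla P(\bar y)$. Hence
\begin{equation}\label{eq:diff}
\|G_j(\cdot,y')-\bar G(\cdot,y')\|_{L^\infty(V)}\les r|y'-\bar y|.
\end{equation}

\textbf{Step 2: Transversality.} For $y'\in\overline Y\setminus\{\bar y\}$ and unit vectors $e\in\R^n$, set
\[
g_{y'}(z)=\frac{\bar G(z,y')}{|y'-\bar y|^2},\qquad g^e(z)=\frac12N(z)e\cdot e.
\]
Let $\G$ consist of all $g^e$ and of the $g_{y'}$ with $|y'-\bar y|\ge r$. Since $\nabla_yc(\bar x(z),\bar y)$ does not depend on $z$, for $y'=\bar y+Re\in B_{\delta_0}$ we have
\[
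g_{y'}(z)=\text{const}+\int_0^1(1-t)\,\nabla^2_{yy}c(\bar x(z),\bar y+tRe)\,e\cdot e\dd t,
\]
with a constant independent of $z$. As $c\in C^3$, the gradients of the functions in $\G$ have a common bound and a common modulus of continuity, depending only on the data and $x_0$. (For $y'\notin B_{\delta_0}$ this is immediate from the definition.) The formula also shows that, up to additive constants, $g_{\bar y+Re}\to g^e$ in $C^1$ as $R\to0$.

Let $W=\{z\in V\colon\bar x(z)\in\overline X\}$. This set contains $z_0$, and $\bar w$ vanishes outside it. The range of $\nabla\bar x(z)$ is the tangent space of the fibre. So \eqref{ass2} with $x'=\bar x(z_0)$, and its limit as $y'\to\bar y$, give
\begin{equation}\label{eq:trans}
g(z_0)-g(z)\les|\nabla g(z)|\qquad\text{for }g\in\G,\ z\in W.
\end{equation}

Next, $g(z_0)\ge3\lambda$ for all $g\in\G$ if $\e_0$ is small. Indeed, Lemma \ref{lem:ray} and \eqref{eq:close} give $g^e(z_0)\ge4\lambda-O_M(\e_0)$. By \eqref{eq:taylor} for $\bar j$, the same bound holds for $g_{y'}(z_0)$ when $r\le|y'-\bar y|\le\delta$. When $|y'-\bar y|\ge\delta$, we use $\bar G(z_0,y')\ge4\lambda|y'|^2-O(r_0)$, which follows from \eqref{eq:growth} and \eqref{eq:close}, together with $r_0\le\e_0\delta^2$.

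Consequently there is a ball $V_*$ centred at $z_0$, of radius independent of $M$ and $\e_0$, such that
\begin{equation}\label{eq:core}
g\ge2\lambda\ \text{ for all }g\in\G\qquad\text{and}\qquad\bar w\ges1\qquad\text{in }V_*.
\end{equation}
Moreover, by \eqref{eq:trans}, $|\nabla g|\ges1$ on $W\cap\{g\le\lambda\}$. Lemma \ref{lem:shell}, applied on each $V_i$, gives for every subfamily $\G'\subset\G$ and every $t>0$
\begin{equation}\label{eq:shell}
\int_{\{|\inf_{\G'}g|\le t\}}\bar w\dd z\les t,\qquad\text{and in particular}\qquad\int_{\{|\mu|\le t\}}\bar w\dd z\les t.
\end{equation}

\textbf{Step 3: Freezing the domain of integration.} By \eqref{eq:w} and \eqref{eq:small}, we may replace the integrand in \eqref{eq:lin} by $\detp(N+\e B)\,\bar w$ at a cost $O(r^\alpha)=O(\e_0\e)$. Note that
\begin{equation}\label{eq:det}
0\le\detp(N+\e B)\les(\mu+M\e)_+.
\end{equation}
By \eqref{eq:shell} and \eqref{eq:det}, replacing $K$ by $K_j$ costs $O_M(\e^2)$. We claim that
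\begin{equation}\label{eq:sym}
\int_{K_j\triangle\bar K}\detp(N+\e B)\,\bar w\dd z\les_M\e^{\frac2{1+\alpha}}+\frac r\delta\les\e_0^\beta\e.
\end{equation}
Cover $\overline Y\setminus B_r(\bar y)$ by the annuli $D_R=\{R\le|y'-\bar y|\le\min(2R,\delta)\}$, where $R=2^lr<\delta$ and $l\ge0$, and by $D_\delta=\overline Y\setminus B_\delta(\bar y)$. Let $S_R$ be the set of $z$ for which exactly one of $G_j(z,\cdot)$ and $\bar G(z,\cdot)$ is non-negative on all of $D_R$. The sets $S_R$, including $S_\delta$, cover $K_j\triangle\bar K$.

By \eqref{eq:diff}, $|\inf_{y'\in D_R}g_{y'}|\les r/R$ on $S_R$. Hence \eqref{eq:shell} gives $\int_{S_R}\bar w\les r/R$, which accounts for $S_\delta$.

Let now $R<\delta$ and $z\in S_R$. One of the two functions is negative somewhere in $D_R$, so \eqref{eq:taylor} gives $\mu(z)\les_M\e(R)$. By \eqref{eq:det}, the determinant is then $O_M(\e(R))$, and it vanishes unless $|\mu(z)|\les_M\e(R)$. Using also the second bound in \eqref{eq:shell}, we obtain
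\[
\int_{S_R}\detp(N+\e B)\,\bar w\dd z\les_M\e(R)\min\Big\{\frac rR,\e(R)\Big\}\le\min\big\{\e2^{-l(1-\alpha)},\e^22^{2l\alpha}\big\}.
\]
Summing over $l$, with the sum split at $2^{l(1+\alpha)}=1/\e$, proves \eqref{eq:sym}.

\textbf{Step 4: Linearisation.} Set
\[
\gamma_0=\int_{\bar K}\detp N\;\bar w\dd z,\qquad\A=\int_{\bar K\cap\{\mu>0\}}\operatorname{cof}N\;\bar w\dd z.
\]
Consider the remainder $\detp(N+\e B)-\detp N-\e\mathbf 1_{\{\mu>0\}}\tr(\operatorname{cof}N\,B)$. It is $O_M(\e^2)$ on $\{\mu>M\e\}$, zero on $\{\mu<-M\e\}$, and $O_M(\e)$ on $\{|\mu|\le M\e\}$. By \eqref{eq:shell}, its integral against $\bar w$ is $O_M(\e^2)$. This proves \eqref{eq:lin}.

Finally, $|\A|\les1$. By \eqref{eq:core}, $V_*\subset\bar K$, and on $V_*$ we have $N\ge4\lambda\,\Id$ and $\bar w\ges1$. Thus $\A\ges\Id$, with constants independent of $M$.
\end{proof}

\section{Main argument}\label{sec:main}

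\begin{proof}[Proof of Theorem \ref{thm:main}]
We keep the notation of Section \ref{sec:linfty}. Let $\theta,\eta,C_0,M_0$ be given by Lemma \ref{lem:flat} for the constant $\Lambda_0$ of Proposition \ref{prop}. Set
\[
M=\max\Big\{M_0,\ \theta^{-2-\alpha}\Big(1+\frac{2C_0}{1-\theta^\alpha}\Big)\Big\}.
\]
We then take $\e_0$ small, and $\delta$, $r_0$ as in \eqref{eq:param}.

\textbf{Step 1: Comparison.} Suppose that $\bar y$, $r$ and $P$ satisfy \eqref{eq:flat}, and that
\[
v(\xi)=\frac{(\phi-P)(\bar y+r\xi)}{\e r^2}\qquad\text{satisfies}\quad|v|\le1\ \text{ in }\overline B_1.
\]
We claim that \eqref{eq:visc} holds with the matrix $\A$ of Proposition \ref{prop} and $\gamma=(\rho_1(\bar y)-\gamma_0)/\e$.

Let $h$ and $\xi$ be as in \eqref{eq:visc}. After adding a constant to $h$ we have $h(\xi)=v(\xi)$. Set
\[
\zeta(y)=P(y)+\e r^2h\Big(\frac{y-\bar y}r\Big),\qquad\hat y=\bar y+r\xi.
\]
For $K\subset V$ let
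\[
I(y,K)=\int_K\detp\big(\nabla^2\zeta(y)+\nabla^2_{yy}c(\chi(y,\nabla\zeta(y),z),y)\big)\,w(y,\nabla\zeta(y),z)\dd z.
\]

Assume first that $\xi$ is the only maximum point of $v-h$. For $\tau>0$ let
\[
E=\{y\in B_r(\bar y)\colon\zeta(y)-\tau<\phi(y)\}.
\]
These open sets shrink to $\hat y$ as $\tau\to0$. For small $\tau$, the triples $j(y)=(y,\zeta(y)-\tau,\nabla\zeta(y))$ with $y\in E$ are admissible. Let $\tilde\phi$ be the continuous function equal to $\zeta-\tau$ in $E$ and to $\phi$ elsewhere.

If $T(x)\in E$, the minimum of $c(x,\cdot)+\tilde\phi$ is strictly smaller than that of $c(x,\cdot)+\phi$. It is therefore attained at some $y\in E$. Then $x\in\Sigma(y,\nabla\zeta(y))$ and $\nabla^2\zeta(y)+\nabla^2_{yy}c(x,y)\ge0$. In particular $\sum_i\omega_i(x)=1$. Whenever $\omega_i(x)>0$, we have $x=\chi_i(y,\nabla\zeta(y),z)$, and $z\in K_{j(y)}$ by minimality. The area formula and \eqref{eq:jac}, summed over $i$, give
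\[
\rho_1(E)=\rho_0(T^{-1}(E))\le\int_EI(y,K_{j(y)})\dd y.
\]
We insert \eqref{eq:lin}, divide by $|E|$ and let $\tau\to0$. Since $\rho_1(\hat y)=\rho_1(\bar y)+O(\e_0\e)$ by \eqref{eq:small}, we find $Lh(\xi)\ge\gamma-O_M(\e_0^\beta)$.

Assume next that $\xi$ is the only minimum point of $v-h$. This time let
\[
E=\{y\in B_r(\bar y)\colon\phi(y)<\zeta(y)+\tau\},\qquad j(y)=(y,\zeta(y)+\tau,\nabla\zeta(y)).
\]
Let $y\in E$, let $z\in K_{j(y)}$ satisfy $\mu(z)>2M\e$, and put $x=\chi(y,\nabla\zeta(y),z)$. In $B_r(\bar y)$ the Hessian of $c(x,\cdot)+\zeta$ is bounded below by $\mu(z)-M\e-O(r)>0$. So the critical point $y$ is the unique minimiser of this function in $B_r(\bar y)$. In particular, on each chart the map $(y,z)\mapsto x$ is injective on the set of such pairs. Moreover,
\[
c(x,y')+\phi(y')\ge c(x,y)+\zeta(y)+\tau>c(x,y)+\phi(y)\qquad\text{for all }y'\in\overline Y\setminus E.
\]
For $y'\in B_r(\bar y)$ the first inequality follows from $\phi(y')\ge\zeta(y')+\tau$, and otherwise it follows from $z\in K_{j(y)}$. Hence every minimiser of $c(x,\cdot)+\phi$ lies in $E$. The area formula now gives
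\[
\rho_1(E)\ge\int_EI\big(y,K_{j(y)}\cap\{\mu>2M\e\}\big)\dd y.
\]
As before, we deduce $Lh(\xi)\le\gamma+O_M(\e_0^\beta)$. For $\e_0$ small, both errors are at most $\eta$, and the claim follows.

\textbf{Step 2: Iteration.} Fix $\bar y\in B_{r_0}$, and let $r_l=\theta^lr_0$ and $\e_l=\e(r_l)=\theta^{l\alpha}\e_0$. Starting from $P_0$, we construct polynomials $P_l$ of degree at most two such that
\begin{equation}\label{eq:iter}
|\phi-P_l|\le\e_lr_l^2\ \text{ in }B_{r_l}(\bar y),\qquad|P_{l+1}-P_l|\le C_0\e_l\big(r_l^2+|\cdot-\bar y|^2\big)\ \text{ in }\R^n.
\end{equation}
By \eqref{eq:param}, $|\phi-P_0|\le\e_0R^2$ in $B_R(\bar y)$ for all $R\in[r_0,\delta]$. This gives the first bound for $l=0$.

Suppose that $P_0,\dots,P_l$ have been constructed. If $r_{i+1}\le R\le r_i$ with $i<l$, then in $B_R(\bar y)$
\[
|\phi-P_l|\le\e_ir_i^2+2C_0r_i^2\sum_{i'\ge i}\e_{i'}\le M\e_{i+1}r_{i+1}^2\le M\e(R)R^2.
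\]
If $r_0\le R\le\delta$, then similarly $|\phi-P_l|\le\e_0R^2+2C_0R^2\sum_{i\ge0}\e_i\le M\e_0R^2$. So \eqref{eq:flat} holds for $P=P_l$ and $r=r_l$. By Step 1, Lemma \ref{lem:flat} applies and provides a polynomial $q$. Then $P_{l+1}=P_l+\e_lr_l^2\,q((\cdot-\bar y)/r_l)$ has the required properties.

By \eqref{eq:iter}, the $P_l$ converge to a polynomial $P_{\bar y}$ with
\[
|\phi(y)-P_{\bar y}(y)|\les r_0^{-\alpha}|y-\bar y|^{2+\alpha}\qquad\text{for }y\in B_{r_0}(\bar y).
\]
This holds uniformly in $\bar y\in B_{r_0}$. By Campanato's characterisation of H\"older spaces, $\phi\in C^{2,\alpha}(B_{r_0/2})$.

\textbf{Step 3: Regularity of the map.} By \eqref{eq:growth}, for $x$ close to $x_0$ all minimisers of $c(x,\cdot)+\phi$ are close to $0$. They thus solve $\nabla\phi(y)+\nabla_yc(x,y)=0$. The left-hand side is $C^{1,\alpha}$, and its derivative in $y$ at $(x_0,0)$ is positive definite by Lemma \ref{lem:ray}. By the implicit function theorem, there is an open neighbourhood $U(x_0)\subset X$ in which the minimiser $T(x)$ is unique, lies in $B_{r_0/2}$ and is $C^{1,\alpha}$. There, $\nabla^2\phi(T)+\nabla^2_{yy}c(\cdot,T)>0$, and
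\[
\nabla T=-\big(\nabla^2\phi(T)+\nabla^2_{yy}c(\cdot,T)\big)^{-1}\big(\nabla^2_{xy}c(\cdot,T)\big)^T
\]
has rank $n$. Also $\nabla\psi=-\nabla_xc(\cdot,T)\in C^{1,\alpha}(U(x_0))$.

Let $X'$ be the union of the sets $U(x_0)$ over all good points $x_0$, and let $Y'=T(X')$. Then $\rho_0(X')=1$. The set $Y'$ is open because submersions are open maps, and $\rho_1(Y')\ge\rho_0(X')=1$.
\end{proof}

\section{Counterexamples}\label{sec:examples}
In both examples small singularities accumulate on a nowhere dense set of positive measure, as in Schaeffer's examples for the obstacle problem \cite{Schaeffer}. The first also uses the slowly varying Hessians familiar from functions with continuous Laplacian that are not $C^2$. We omit normalising constants.

\begin{proof}[Proof of Theorem \ref{thm:sharp} \textup{(i)}]
Write $x=(\xi,z)\in\R^2\times\R$. Up to functions of $x$ or $y$ alone, the cost is $-\xi\cdot y+\frac z2|y|^2$. Let $Y=B_1$, $X=\{1<z<3,\ |\xi|<z\}$ and $\rho_0=1$.

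\textbf{Step 1: The potential.} For $\tau\in[0,2]$ define $\nu(\tau)\ge0$ by
\begin{equation}\label{eq:level}
\int_1^3(z-\tau)_+(z+\nu(\tau))\dd z=\int_1^3z^2\dd z=\frac{26}3.
\end{equation}
Then $A(\tau)=\operatorname{diag}(-\tau,\nu(\tau))$ is continuous and $A(0)=0$. Write $[t]=\min(t_+,2)$. Given a small $\eta>0$, choose a smooth path $\tilde A(t)$ of symmetric matrices which vanishes for $t\le0$, is constant for $t\ge3$, and stays within $\eta/2$ of $A([t])$. Set
\[
t(y)=\sigma\log\frac\eta{|y|},\qquad\tau(y)=[t(y)],\qquad u(y)=\frac12\tilde A(t(y))y\cdot y.
\]
Then $u$ is smooth and supported in $\overline B_\eta$. The function $\tau$ is radially non-increasing, with $\tau(0)=2$. If $\sigma>0$ is small enough,
\begin{equation}\label{eq:block}
|\nabla^2u(y)-A(\tau(y))|\le\eta,\qquad\tau(\eta y)\le\tau(y)+\eta.
\end{equation}
A segment starting at $y$ spends a fraction $O(\eta)$ of its length in $B_{\eta|y|}$. So if its direction is $e$, the average of $-\partial_{ee}u$ over it is at most $\tau(y)+O(\eta)$.

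Let $F\subset Y$ be compact, nowhere dense and of positive measure. Choose balls $B^i=B_{r_i}(y_i)\Subset Y\setminus F$ with disjoint closures, whose centres accumulate at every point of $F$. Take $\eta_i\to0$ with all $\eta_i$ small, and let $u_i$, $\tau_i$ be the corresponding functions. Define
\[
\phi(y)=\sum_ir_i^2u_i\Big(\frac{y-y_i}{r_i}\Big),\qquad\hat\tau(y)=\tau_i\Big(\frac{y-y_i}{r_i}\Big)\ \text{ for }y\in B^i.
\]
Then $\phi\in C^{1,1}(\R^2)$, and $\nabla\phi=0$ outside the balls.

\textbf{Step 2: The target density.} Let
\[
z^*(y)=\sup_{y'\ne y}\frac{-2\big(\phi(y')-\phi(y)-\nabla\phi(y)\cdot(y'-y)\big)}{|y'-y|^2}.
\]
A point $y$ minimises $y'\mapsto\phi(y')+\frac z2|y'|^2-\xi\cdot y'$ over $\R^2$ if and only if $\xi=\nabla\phi(y)+zy$ and $z\ge z^*(y)$. It is the only minimiser if $z>z^*(y)$.

By Taylor's formula, the quotient defining $z^*$ is a convex combination of averages of $-\partial_{ee}\phi$ over segments starting at $y$. Split such a segment into its intersections with the balls and the remainder, and apply Step 1 to each intersection. This gives
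\begin{equation}\label{eq:zstar}
z^*\le\tfrac12\ \text{ outside }\bigcup_iB^i,\qquad\hat\tau-\eta_i\le z^*\le\max\{\hat\tau+O(\eta_i),\tfrac12\}\ \text{ in }B^i.
\end{equation}
The lower bound comes from \eqref{eq:block} on letting $y'\to y$.

For $1<z<3$ let $T(\xi,z)$ be the minimiser, which is unique a.e. If $\xi/z$ lies outside the balls, then $T(\xi,z)=\xi/z$. Conversely, if $T(\xi,z)$ lies outside the balls, it equals $\xi/z$. Hence $T(\xi,z)\in Y$ exactly when $|\xi|<z$. By the area formula, $T$ is the optimal map from $\rho_0$ to
\[
\rho_1(y)=\int_{\max\{1,z^*(y)\}}^3\det(\nabla^2\phi(y)+z\,\Id)\dd z,\qquad y\in Y.
\]
This function equals $26/3$ a.e.\ outside the balls. In $B^i$ it is continuous, because $\phi$ is smooth there and $C^1$ everywhere, and it equals $26/3$ near $\partial B^i$. By \eqref{eq:level}, \eqref{eq:block} and \eqref{eq:zstar}, it is $26/3+O(\eta_i)$ in $B^i$. Since $\eta_i\to0$, it follows that $\rho_1$ has a positive continuous representative on $\overline Y$.

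\textbf{Step 3: Discontinuity.} Suppose that $T$ has a continuous representative on an open set $X'\subset X$ of full measure. By continuity, $T(x)$ is then a minimiser for every $x\in X'$. The set $X'$ contains a point $(zy,z)$ with $y\in F$ and $1<z<\frac32$. It therefore contains $z\overline{B^i}\times\{z\}$ for some $i$. The continuous map $y\mapsto T(zy,z)$ is the identity on $\partial B^i$, so by Brouwer's theorem it takes the value $y_i$. This is impossible, because $z^*(y_i)\ge2-\eta_i>z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp} \textup{(ii)}]
Let $c(x,y)=-x_1y+\frac12a(x_2)y^2$, where $a$ is smooth, $a=0$ on $(-\infty,0]$ and $a=1$ on $[1,\infty)$. Since $\partial_{x_1}c=-y$, condition \eqref{ass1} holds.

Let $F\subset[-1,1]$ be a Cantor set of positive measure containing $\pm1$. Write its bounded gaps as $(y_i-2r_i,y_i+2r_i)$, and let $J=\bigcup_i(y_i-r_i,y_i+r_i)$. Choose $b\in C_c^\infty(-2,2)$ with $b(t)=12t^2-4$ for $|t|\le1$ and $b\ge0$ elsewhere. Take $\kappa_i>0$ so small that
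\[
f(y)=\sum_i\kappa_ib\Big(\frac{y-y_i}{r_i}\Big)
\]
converges in $C^\infty$ and $f\ge-\frac12$. Let $f_0$ be smooth, zero on $[-1,1]$, positive elsewhere, and equal to $1$ for large $|y|$. Let $\Gamma\in C^{1,1}(\R)$ be a convex function with $\Gamma''=f_0+\frac12f\mathbf 1_{\R\setminus J}$, and set
\[
\phi(y)=\Gamma(y)+\sum_i\kappa_ir_i^2\Big(1-\frac{(y-y_i)^2}{r_i^2}\Big)_+^2,\qquad\text{so that}\quad\phi''=\Gamma''+f\mathbf 1_J.
\]

Let $T(x)$ minimise $c(x,\cdot)+\phi$ over $\R$. For $x_2\ge1$, the map $T(\cdot,x_2)$ is the inverse of the bi-Lipschitz map $y\mapsto y+\phi'(y)$. It sends $\mathrm dx_1$ to $(1+\phi'')\dd y$. For $x_2\le0$, note that $\phi\ge\Gamma$ with equality outside $J$, and that $\Gamma$ is affine on each component of $J$. So $T(\cdot,x_2)$ is the generalised inverse of $\Gamma'$, and it sends $\mathrm dx_1$ to $\Gamma''\dd y$. The sum of the two densities is the smooth function
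\[
1+\phi''+\Gamma''=1+2f_0+f.
\]

Let $Y=(-3,3)$, and let $0\le\omega\in C_c^\infty(Y)$ equal $1$ on $[-2,2]$. Let $0\le\tilde\omega\in C_c^\infty(\R\setminus[0,1])$ have unit mass on each of the two half-lines. Set $\rho_0(x)=\tilde\omega(x_2)\omega(T(x))$. For $x_2\notin[0,1]$, the map $T$ is monotone in $x_1$, jumps only across subintervals of $[-1,1]$, and is smooth where $|T|>1$. Hence $\rho_0\in C_c^\infty(X)$ for a large ball $X$. The map $T$ is optimal from $\rho_0$ to $\rho_1=\omega\,(1+2f_0+f)\in C_c^\infty(Y)$.

At $y_i+r_i$ the function $\phi''$ jumps from $8\kappa_i$ to $4\kappa_i$, and these points accumulate at every point of $F$. Therefore $T$ is not $C^1$ near any point of
\[
\{y+\phi'(y)\colon y\in F\}\times\{x_2>1\colon\tilde\omega(x_2)>0\},
\]
and this set has positive $\rho_0$-measure.
\end{proof}

\end{document}
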